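\documentclass[a4paper]{article}
\usepackage{amssymb,amsfonts,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\stat}[1]{\bigskip\noindent\textbf{#1}}
\newcommand{\done}{\hfill$\square$\bigskip}
\numberwithin{equation}{section}

\begin{document}

\title{The cohomology of compact connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be any compact connected Lie group, with maximal torus $T$. We show that the integral cohomology ring of $G$ is the cohomology of an explicit Clifford algebra, written down from a presentation of $H^*(G/T)$ and one Steenrod square of each generator. It follows that the Serre spectral sequence of $G\to G/T$ degenerates at $E_3$ over the integers, with no additive extensions. This proves the conjectures of Kac and Marlin for all $G$. We also give a closed formula for the groups $H^*(G)$ in terms of the Chow ring of $G$, and a presentation of the ring $H^*(SU(n)/\Z_m)$ for every divisor $m$ of $n$. The case $m=n$ is Duan's theorem on $PU(n)$.

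\begin{description}
\item[2020 Mathematics Subject Classification:] 57T10, 55R20, 57T35
\item[Key words:] Lie groups; cohomology; Serre spectral sequence; Clifford algebra.
\end{description}
\end{abstract}

\section{Introduction}

Let $G$ be a compact connected Lie group of rank $\ell$ with a maximal torus $T$. Duan \cite{D1} computed the integral cohomology ring $H^*(G)$ for $G=PU(n)$. We determine this ring for every $G$, whatever its type and fundamental group. Coefficients are integral unless they are shown, and $\Bbbk$ denotes an arbitrary commutative ring.

The ring $H^*(G/T)$ is torsion free and lies in even degrees \cite{BS}. The Serre spectral sequence of $G\to G/T$ starts with the Koszul complex
\begin{equation}
E_2^{*,*}(G;\Bbbk)=H^*(G/T)\otimes H^*(T)\otimes\Bbbk
\end{equation}
of the transgression $\tau:H^1(T)\to H^2(G/T)$. By Grothendieck \cite{G}, the quotient
\[
A(G):=H^*(G/T)/\langle\im\tau\rangle
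\]
is the Chow ring of the complexification of $G$.

Choose homogeneous generators $x_1,\dots,x_N$ of the ring $H^*(G/T)$, of positive degrees, such that $x_1,\dots,x_\ell$ are the transgressions of a basis of $H^1(T)$. The set need not be minimal. There is then a homogeneous presentation with as many relations as generators (Lemma 3.1),
\begin{equation}\label{pres}
H^*(G/T)=P/\langle f_1,\dots,f_N\rangle,\qquad P=\Z[x_1,\dots,x_N].
\end{equation}
Choose classes $s_j\in H^{2\deg x_j-2}(G/T)$ such that
\begin{equation}\label{sj}
s_j\equiv Sq^{\deg x_j-2}x_j \bmod 2,\qquad s_j=x_j\ \text{ for } j\le\ell .
\end{equation}
Presentations of $H^*(G/T)$ and formulae for its Steenrod squares are available in all types \cite{DZ1,DZ3}. For $f,g\in P$ put
\begin{equation}\label{bracket}
\{f,g\}:=\sum_{j=1}^N s_j\,\frac{\partial f}{\partial x_j}\,\frac{\partial g}{\partial x_j}\ \in H^*(G/T).
\end{equation}
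We shall see that $\{f_a,f_a\}$ is divisible by $2$. Write $f\mapsto\bar f$ for the map $P\to\bar P:=\Z[x_{\ell+1},\dots,x_N]$ that sets $x_1,\dots,x_\ell$ equal to zero, so that $A(G)=\bar P/\langle\bar f_1,\dots,\bar f_N\rangle$. For $a\le b$ let $q_{ab}\in\bar P$ be any polynomial of degree $\deg f_a+\deg f_b-2$ such that
\begin{equation}\label{qab}
q_{aa}=\tfrac12\{f_a,f_a\},\qquad q_{ab}=\{f_a,f_b\}\quad(a<b)\qquad\text{in }A(G).
\end{equation}
Here the division by $2$ is carried out in $H^*(G/T)$. Let $\mathcal C(G)$ be the differential graded $\bar P$-algebra with generators $\xi_1,\dots,\xi_N$, $\deg\xi_a=\deg f_a-1$, defined by
\begin{equation}\label{model}
\xi_a^2=q_{aa},\qquad \xi_a\xi_b+\xi_b\xi_a=q_{ab}\quad(a<b),\qquad d\xi_a=\bar f_a .
\end{equation}

\stat{Theorem A.} \textsl{For every compact connected Lie group $G$ and every $\Bbbk$ there is an isomorphism of graded $\Bbbk$-algebras}
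\[
H^*(G;\Bbbk)\cong H^*(\mathcal C(G)\otimes\Bbbk).
\]

The terms $q_{ab}$ affect only the product, and only at the prime $2$. This leads to the second result.

\stat{Theorem B.} \textsl{For every compact connected Lie group $G$ and every $\Bbbk$,}
\begin{enumerate}
\item[i)] $E_3^{*,*}(G;\Bbbk)=E_\infty^{*,*}(G;\Bbbk)$\textsl{;}
\item[ii)] $H^k(G;\Bbbk)\cong\bigoplus_{i+j=k}E_3^{i,j}(G;\Bbbk)$ \textsl{as $\Bbbk$-modules, for all $k$;}
\item[iii)] \textsl{if $2$ is invertible in $\Bbbk$, then $H^*(G;\Bbbk)\cong E_3^{*,*}(G;\Bbbk)$ as graded $\Bbbk$-algebras.}
\end{enumerate}

Part iii) fails for $\Bbbk=\Z$ (Examples 4.4 and 6.2). The additive structure can be given in closed form. Let $w_1,\dots,w_\ell$ be the degrees of the basic invariants of the Weyl group on the Lie algebra of $T$, so that the free part of $H^*(G)$ has Poincar\'e polynomial $\prod_i(1+u^{2w_i-1})$. For a prime $p$ and $k\ge1$, let $\mathcal P_k(u)$ be the Poincar\'e polynomial of the $\F_p$-vector space $p^{k-1}A(G)/p^kA(G)$.

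\stat{Theorem C.} \textsl{There are positive integers $w_{k,1},\dots,w_{k,\ell}$, unique up to order, with}
\begin{equation}\label{degrees}
\mathcal P_k(u)\prod_{i=1}^\ell(1-u^{2w_{k,i}})=\prod_{i=1}^\ell(1-u^{2w_i}).
\end{equation}
\textsl{Put $\Phi_k(u)=\mathcal P_k(u)\prod_i(1+u^{2w_{k,i}-1})$. The number of cyclic summands of order $p^k$ in $H^j(G)$ is the coefficient of $u^j$ in}
\[
\frac{u}{1+u}\bigl(\Phi_k(u)-\Phi_{k+1}(u)\bigr).
\]

As an application, Theorem D in Section 6 presents the ring $H^*(SU(n)/\Z_m)$ by generators and relations. That section also evaluates the algebra (\ref{model}) for the groups $PSO(2n)$ and the half-spin groups.

The integral cohomology of Lie groups has so far been computed family by family. Borel \cite{B,B1} treated $SU(n)$, $Sp(n)$, $G_2$ and $F_4$, and Pittie \cite{P} treated $SO(n)$ and $Spin(n)$. Duan and Zhao \cite{DZ2,D3} covered all simply connected groups, and Duan \cite{D1,D2} the adjoint groups $PU(n)$, $PSp(n)$, $PE_6$ and $PE_7$. The mod $p$ cohomology of quotients of the classical groups was studied by Baum and Browder \cite{BB}. For field coefficients, parts i) and ii) of Theorem B are due to Leray and Kac, see \cite{K}; the case $k=1$ of (\ref{degrees}) is also in \cite{K}. Over $\Z$, parts i) and ii) are the conjectures of Kac \cite{K} and Marlin \cite{M}, in the form recorded in \cite[\S1]{DZ2}. They were confirmed in \cite{DZ2} for simply connected groups.

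There are also general theorems that express the cohomology of a homogeneous space as a torsion product, additively \cite{GM} and, with $2$ inverted, multiplicatively \cite{F1}. They require the groups involved to have no torsion over the coefficient ring, so they do not reach $G$ at the torsion primes of its universal cover. The closest precedent for the product (\ref{model}) is Franz's twisted product for smooth toric varieties \cite{F2}. His twisting terms have the shape that (\ref{qab}) takes on linear relations.

Our method is to make the cochains of $G/T$ an algebra over the whole polynomial ring $P$, over which $H^*(G/T)$ is a quotient by a regular sequence. Two ideas come from the theory of ring spectra. The first is that a polynomial ring is built from even cells as an $E_2$-algebra; see \cite{ABM}, and \cite{H} for related results over $\F_p$. The second is that products on regular quotients are governed by quadratic forms \cite{S,JW}. The main new step is the computation of the quadratic form, in Lemmas 3.3 and 4.2.

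Section 2 contains the algebra we need, and Section 3 applies it to cochains. Theorems A and B are proved in Section 4, and Theorem C in Section 5. Section 6 is devoted to the classical groups.

\section{Clifford complexes}

Let $B$ be a commutative ring graded in even degrees. A \textsl{dg $B$-algebra} is associative and unital, with $B$-bilinear product and $B$-linear differential of degree $1$. It is \textsl{even} if its cohomology vanishes in odd degrees. Elements are homogeneous, and $|\alpha|=\deg\alpha$.

Given $f_1,\dots,f_N\in B$ and $q_{ab}\in B$ of degree $|f_a|+|f_b|-2$ for $a\le b$, let $\Cl(B;f,q)$ be the dg $B$-algebra generated by $\xi_1,\dots,\xi_N$ with
\[
\xi_a^2=q_{aa},\qquad\xi_a\xi_b+\xi_b\xi_a=q_{ab}\quad(a<b),\qquad d\xi_a=f_a .
\]
The differential is well defined because the $f_a$ are central. As in any Clifford algebra, the increasing monomials in the $\xi_a$ form a $B$-basis. In this basis the underlying complex is the Koszul complex of $f$, whatever $q$ is. We call $f$ \textsl{regular} if this complex is a resolution of $B/\langle f_1,\dots,f_N\rangle$.

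\stat{Lemma 2.1.} \textsl{Let $\kappa,\lambda_1,\dots,\lambda_N\in B$ satisfy $|\kappa\lambda_a\lambda_b|=|q_{ab}|$, and put}
\[
q'_{aa}=q_{aa}+\kappa\lambda_a^2,\qquad q'_{ab}=q_{ab}+2\kappa\lambda_a\lambda_b\quad(a<b).
\]
\textsl{Let $\iota$ be the $B$-linear antiderivation of $C=\Cl(B;f,q)$ with $\iota\xi_a=\lambda_a$.}
\begin{enumerate}
\item[i)] \textsl{$\Cl(B;f,q')$ is isomorphic to the complex $C$ with the product}
\[
\alpha*\beta=\alpha\beta-(-1)^{|\alpha|}\kappa\,\iota\alpha\,\iota\beta .
\]
\item[ii)] \textsl{If $\lambda_a=Df_a$ for a derivation $D$ of $B$, then $\Cl(B;f,q')$ and $C$ have isomorphic cohomology $B$-algebras.}
\end{enumerate}

\noindent\textbf{Proof.} The maps $\iota^2$ and $\iota d+d\iota$ are derivations that vanish on generators, so they are zero. Hence $d$ is an antiderivation for $*$, and $\iota(\alpha*\beta)=\iota(\alpha\beta)$. Both $(\alpha*\beta)*\gamma$ and $\alpha*(\beta*\gamma)$ are therefore equal to
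\[
\alpha\beta\gamma-\kappa\bigl((-1)^{|\alpha|}\iota\alpha\,\iota\beta\,\gamma+(-1)^{|\alpha|+|\beta|}\iota\alpha\,\beta\,\iota\gamma+(-1)^{|\beta|}\alpha\,\iota\beta\,\iota\gamma\bigr).
\]
Since $\xi_a*\xi_b=\xi_a\xi_b+\kappa\lambda_a\lambda_b$, the assignment $\xi_a\mapsto\xi_a$ defines a map of dg algebras $\Cl(B;f,q')\to(C,*)$. It is unitriangular on increasing monomials, which proves i).

For ii), let $D$ act on $C$ through the coefficients of the increasing monomials. Then $Dd-dD=\iota$, so $\iota$ takes cocycles to coboundaries. Thus $\alpha*\beta$ and $\alpha\beta$ are cohomologous whenever $\alpha$ and $\beta$ are cocycles.\done

Let $M$ be an even dg $B$-algebra, and let $\mathfrak a$ be the kernel of $B\to H^*(M)$. For $f,g\in\mathfrak a$ choose $z,w\in M$ with $dz=f$ and $dw=g$. Then $z^2$ and $zw+wz$ are cocycles, and we set
\begin{equation}\label{forms}
\mathbf q(f)=[z^2],\qquad\mathbf b(f,g)=[zw+wz]\ \in H^*(M).
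\end{equation}

\stat{Lemma 2.2.} \textsl{The classes (\ref{forms}) are independent of $z$ and $w$, and are preserved by maps of even dg $B$-algebras. The pairing $\mathbf b$ is symmetric and $B$-bilinear, $\mathbf b(\mathfrak a^2,\mathfrak a)=0$, and $\mathbf b(f,f)=2\mathbf q(f)$.}

\bigskip\noindent\textbf{Proof.} As $M$ is even, $z$ can only be changed by a coboundary $dv$. This changes $z^2$ by $d(vz-zv+v\,dv)$ and $zw+wz$ by $d(vw-wv)$. The other statements follow from the definition, since $\mathfrak a$ annihilates $H^*(M)$.\done

The next lemma is a differential graded form of results of Strickland \cite{S} and Jeanneret--W\"uthrich \cite{JW}.

\stat{Lemma 2.3.} \textsl{Let $M$ be a dg $B$-algebra, cofibrant as a dg $B$-module, whose unit induces $B/\langle f_1,\dots,f_N\rangle\cong H^*(M)$ with $f$ regular. Let $q_{aa},q_{ab}\in B$ be any representatives of $\mathbf q(f_a)$ and $\mathbf b(f_a,f_b)$. Then, for every evenly graded commutative $B$-algebra $B'$, there is an isomorphism of $B'$-algebras}
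\[
H^*(B'\otimes_B\Cl(B;f,q))\cong H^*(B'\otimes_BM).
\]

\noindent\textbf{Proof.} Tensor products and homotopies are over $B$. Put $C=\Cl(B;f,q)$ and choose $z_a\in M$ with $dz_a=f_a$. Let $h:C\to M$ be the $B$-linear map that sends each increasing monomial in the $\xi_a$ to the same monomial in the $z_a$. It is a chain map, and a quasi-isomorphism because $f$ is regular. Both modules are cofibrant, so $h$ is a homotopy equivalence. It suffices to show that $h$ is multiplicative up to homotopy.

Let $K_a$ be the subcomplex $B\oplus B\xi_a$ of $C$. For a word $W=(a_1,\dots,a_k)$ put $K_W=K_{a_1}\otimes\dots\otimes K_{a_k}$. Multiplication defines chain maps $\pi_W:K_W\to C$ and, after replacing $\xi_a$ by $z_a$, $\mu_W:K_W\to M$. We claim that
\begin{equation}\label{word}
\mu_W\simeq h\pi_W .
\end{equation}
We use induction on the length of $W$, and then on its number of inversions. If $W$ is strictly increasing, the two maps are equal. Otherwise $W$ has adjacent letters $a\ge b$. Define a chain map $r$ on $K_a\otimes K_b$ as follows.

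If $a=b$, let $r:K_a\otimes K_a\to K_a$ be the multiplication of $C$. If $a>b$, let $r:K_a\otimes K_b\to K_b\otimes K_a$ interchange the factors of $1\otimes1$, $\xi_a\otimes1$ and $1\otimes\xi_b$, and let
\[
r(\xi_a\otimes\xi_b)=q_{ba}(1\otimes1)-\xi_b\otimes\xi_a .
\]
In both cases $r$ commutes with the maps to $C$. It commutes with the maps to $M$ except on the top basis element $\xi_a\otimes\xi_b$, where the difference is $z_a^2-q_{aa}$ or $z_az_b+z_bz_a-q_{ba}$. By hypothesis this is a coboundary $dv$. The map that sends $\xi_a\otimes\xi_b$ to $v$, and the other three basis elements to zero, is then a homotopy.

Tensoring $r$ with identity maps gives $r:K_W\to K_{W'}$, where $W'$ is shorter than $W$ or has fewer inversions. Now $\mu_W\simeq\mu_{W'}r\simeq h\pi_{W'}r=h\pi_W$, which proves (\ref{word}). For $W=(1,\dots,N,1,\dots,N)$ we have $K_W=C\otimes C$, and (\ref{word}) is the required homotopy.\done

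\section{Cochains of the flag manifold $G/T$}

\subsection{The presentation (\ref{pres})}

We use the following known fact: for every prime $p$ the algebra $H^*(G/T;\F_p)$ is a complete intersection, that is, it has a presentation with as many relations as generators. See \cite{K}, or \cite[Lemma 2.5]{DZ2} together with the fact that $G/T$ is a product of flag manifolds of simple groups. For a finite dimensional connected graded algebra over a field, this property does not depend on the chosen homogeneous generators.

\stat{Lemma 3.1.} \textsl{The kernel $\mathfrak a$ of $P\to H^*(G/T)$ is generated by $N$ homogeneous elements. Any $N$ homogeneous generators form a regular sequence.}

\bigskip\noindent\textbf{Proof.} As $H^*(G/T)$ is torsion free, $\mathfrak a\otimes\F_p$ is the kernel of $P\otimes\F_p\to H^*(G/T;\F_p)$. Hence $(\mathfrak a/P^+\mathfrak a)\otimes\F_p$ has dimension $N$ for every $p$, and the finitely generated group $\mathfrak a/P^+\mathfrak a$ is free of rank $N$. A homogeneous basis lifts to generators of $\mathfrak a$.

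Any $N$ generators are regular modulo every $p$, because the quotient is finite dimensional. Their Koszul complex consists of finitely generated free groups in each degree, so it is a resolution over $\Z$ as well.\done

\subsection{Cochains as algebras over polynomial rings}

We work in the derived $\infty$-category of $\Z$, with cohomological grading. The cochains $C^*(X)$ of a pointed space form an augmented $E_\infty$-algebra, naturally in $X$, and hence an augmented $E_2$-algebra. (In this subsection and in Lemma 4.1, $E_2$ and $E_\infty$ refer to the little discs operads.) A polynomial ring on even generators is regarded as a strictly commutative dg algebra with zero differential.

A pointed connected CW complex of finite type is \textsl{even} if its cohomology is torsion free and lies in even degrees. A \textsl{realization} of a class $x\in H^{2k}(X)$, $k\ge1$, is a map of augmented $E_2$-algebras $\Z[x]\to C^*(X)$ that takes the generator to that class. The following lemma is the analogue for cochains of \cite[Proposition 3.15]{ABM}.

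\stat{Lemma 3.2.} \textsl{On an even space, every class of positive degree has a realization.}

\bigskip\noindent\textbf{Proof.} Give $x$ weight $1$, and work with augmented $E_2$-algebras graded by weight, with augmentation ideals in positive weights. Put $F_0=\Z$. Suppose that $F_{j-1}\to\Z[x]$ is an equivalence in weights $<j$. Let $V_j$ be its homotopy fiber in weight $j$, and let $F_j$ be the homotopy pushout of $\Z\leftarrow\mathrm{Free}_{E_2}(V_j)\to F_{j-1}$. This leaves the weights $<j$ unchanged and cones off $V_j$ in weight $j$. So $F_j\to\Z[x]$ is an equivalence in weights $\le j$, and $\Z[x]$ is the homotopy colimit of the $F_j$. The derived $E_2$-indecomposables $Q$ of $\Z[x]$ are therefore $\Sigma V_j$ in weight $j$.

On the other hand, $\Sigma^2Q$ is the reduced two-fold bar construction of $\Z[x]$ \cite{BM}, \cite[\S13]{GKR}. The first reduced bar construction is a single $\Z$, of weight $1$ and degree $2k-1$. The second is therefore, in weight $j$, a single $\Z$ of degree $j(2k-2)$. Thus $V_j$ is a copy of $\Z$ in the odd degree $j(2k-2)+3$.

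Now forget the weights. The algebra $F_1$ is free on a class of degree $2k$, which we send to the given class. The obstruction to extending a map $F_{j-1}\to C^*(X)$ over $F_j$ lies in $H^{j(2k-2)+3}(X)=0$.\done

Let $\phi:P\to\mathcal A$ be a map of $E_2$-algebras, where $P$ is a polynomial ring on even generators. An $E_2$-algebra is an associative algebra in associative algebras, and passage to module categories is a symmetric monoidal functor \cite[\S\S5.1.2, 4.8.5]{L}. So extension of scalars along $\phi$ is a monoidal functor. Its right adjoint is lax monoidal, and makes $\mathcal A$ an associative algebra in $P$-modules. By rectification \cite[\S4.1.8]{L}, this algebra is represented by a dg $P$-algebra $M(\phi)$, cofibrant as a $P$-module, with cohomology ring $H^*(\mathcal A)$. Maps of such algebras are represented by strict maps and inverses of quasi-isomorphisms. For $P=\Z$ we get the underlying associative algebra of $\mathcal A$. The construction has two formal properties.
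\begin{enumerate}
\item[(a)] Suppose that a ring map $P\to P'$ and an $E_2$-map $\mathcal A\to\mathcal A'$ form a homotopy commutative square with $\phi$ and $\phi':P'\to\mathcal A'$. Then $\mathcal A\to\mathcal A'$ underlies a map of $P$-algebras $M(\phi)\to M(\phi')$.
\item[(b)] For any $\phi$ and $\phi'$ we have $M(\phi\otimes\phi')\simeq M(\phi)\otimes_\Z M(\phi')$ as $P\otimes P'$-algebras.
\end{enumerate}

A family $\phi_1,\dots,\phi_N$ of realizations of classes $x_1,\dots,x_N$ on an even space $X$ defines an $E_2$-map
\begin{equation}\label{phi}
\phi:P=\Z[x_1]\otimes\dots\otimes\Z[x_N]\longrightarrow C^*(X)^{\otimes N}\longrightarrow C^*(X),
\end{equation}
because the multiplication of an $E_\infty$-algebra is an $E_\infty$-map. Applying (\ref{forms}) to $M(\phi)$ gives forms $\mathbf q$ and $\mathbf b$ on the kernel of $P\to H^*(X)$, with values in $H^*(X)$. By (a) and Lemma 2.2, they are natural for maps of even spaces, and their values do not change when the family is enlarged.

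\subsection{The form $\mathbf b$}

For a realization $\phi_j$ of $x_j$, the family $(\phi_j,\phi_j)$ defines a map $\Z[x_j',x_j'']\to C^*(X)$. Set
\[
s(\phi_j):=\mathbf q(x_j'-x_j'')\in H^{2|x_j|-2}(X).
\]
This class is natural for pointed maps of even spaces.

\stat{Lemma 3.3.} \textsl{For all $f,g$ in the kernel of $P\to H^*(X)$,}
\[
\mathbf b(f,g)=\sum_j s(\phi_j)\,\frac{\partial f}{\partial x_j}\,\frac{\partial g}{\partial x_j}.
\]

\noindent\textbf{Proof.} We first note that, for any family,
\begin{equation}\label{orth}
\mathbf b(f,g)=0\quad\text{if $f$ and $g$ involve disjoint sets of variables.}
\end{equation}
Indeed, split the family accordingly into $\phi'$ and $\phi''$. By (a) and (b) there is a map of even $P$-algebras $M(\phi')\otimes M(\phi'')\to M(\phi)$. In its source, $f$ and $g$ are the differentials of odd elements $z\otimes1$ and $1\otimes w$, which anticommute.

Now take each $\phi_j$ twice, with variables $x_j'$ and $x_j''$, and put $\delta_j=x_j'-x_j''$. Write $f'=f(x')$ and $f''=f(x'')$. By (\ref{orth}),
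\[
\mathbf b(f'-f'',g'-g'')=\mathbf b(f',g')+\mathbf b(f'',g'')=2\,\mathbf b(f,g).
\]
On the other hand, $f'-f''\equiv\sum_j(\partial f/\partial x_j)'\,\delta_j$ modulo $\langle\delta_1,\dots,\delta_N\rangle^2$, and likewise for $g$. Moreover $\mathbf b(\delta_i,\delta_j)=0$ for $i\ne j$ by (\ref{orth}), while $\mathbf b(\delta_j,\delta_j)=2s(\phi_j)$. Lemma 2.2 gives
\[
\mathbf b(f'-f'',g'-g'')=2\sum_js(\phi_j)\,\frac{\partial f}{\partial x_j}\,\frac{\partial g}{\partial x_j}.
\]
Since $H^*(X)$ is torsion free, we may cancel the factor $2$.\done

\section{Proofs of Theorems A and B}

Fix a realization $\psi$ of the generator $x\in H^2(\mathbb CP^\infty)$. Then $s(\psi)=\lambda x$ for an integer $\lambda$. From now on, every class $z$ of degree $2$ is realized by pulling back $\psi$, so that its realization has $s=\lambda z$.

With this convention, choose realizations $\phi_j$ of the generators $x_j$ in (\ref{pres}). Let $M=M(\phi)$ be the resulting dg $P$-algebra.

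\stat{Lemma 4.1.} \textsl{There is an isomorphism of graded $\Bbbk$-algebras}
\[
H^*(G;\Bbbk)\cong H^*((\bar P\otimes\Bbbk)\otimes_PM).
\]
\textsl{Consequently $H^*(G;\Bbbk)\cong H^*(\Cl(\bar P\otimes\Bbbk;\bar f,q'))$, where $q'_{aa},q'_{ab}\in\bar P$ are any representatives of the images of $\mathbf q(f_a)$ and $\mathbf b(f_a,f_b)$ in $A(G)$.}

\bigskip\noindent\textbf{Proof.} Put $S=\Z[x_1,\dots,x_\ell]$. The space $G$ is the homotopy fiber of the map $G/T\to BT=(\mathbb CP^\infty)^\ell$ given by $x_1,\dots,x_\ell$. By construction, the restriction of $\phi$ to $S$ factors as
\[
S\longrightarrow C^*(BT)\longrightarrow C^*(G/T),
\]
where the first map is an equivalence of augmented $E_2$-algebras. Hence the composite $S\to C^*(G/T)\to C^*(G)$ factors through the augmentation $S\to\Z$. By (a) we get a map of algebras
\[
\bar P\otimes_PM=\Z\otimes_SM\longrightarrow C^*(G).
\]
The tensor product is derived because $M$ is cofibrant, so this map is an equivalence by the Eilenberg--Moore theorem. As $G$ is a finite complex, tensoring with $\Bbbk$ gives the first statement.

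The kernel of $P\to H^*(G/T)$ maps onto the kernel of $\bar P\to A(G)$. So the $q'_{ab}$ lift to representatives in $P$ of $\mathbf q(f_a)$ and $\mathbf b(f_a,f_b)$. The second statement now follows from Lemmas 3.1 and 2.3.\done

\noindent\textbf{Lemma 4.2.} \textsl{The integer $\lambda$ is odd, and $s(\phi_j)\equiv Sq^{|x_j|-2}x_j\bmod2$ for every $j$.}

\bigskip\noindent\textbf{Proof.} Apply Lemma 4.1 to the group $SO(3)=\mathbb RP^3$. Its flag manifold is $S^2$, and we may take $f_1=x_1-2x_2$ and $f_2=x_2^2$. By Lemma 3.3,
\[
2\mathbf q(f_1)=\lambda x_1+4\lambda x_2=6\lambda x_2 .
\]
Hence the generator $\xi_1$ of $H^1(\mathbb RP^3;\F_2)$ has square $3\lambda x_2$. This square is nonzero, so $\lambda$ is odd.

Return to a general $G$. Let $Y\to G/T$ be the Bott--Samelson map of a reduced word for the longest element of the Weyl group \cite{BS}. The manifold $Y$ is even, and its cohomology ring is generated by classes $z_i$ of degree $2$. The map has degree one, so it is injective in mod $2$ cohomology. Write the pullback of $x_j$ as a polynomial $g(z)$. Apply Lemma 3.3 on $Y$ to the relation $f=x_j-g(z)$, using the pullback of $\phi_j$ and the realizations of the $z_i$. Since $\mathbf b(f,f)=2\mathbf q(f)$, we obtain
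\[
s(\phi_j)\equiv\sum_iz_i\Bigl(\frac{\partial g}{\partial z_i}\Bigr)^2\quad\text{in }H^*(Y;\F_2).
\]
The right side equals $Sq^{|g|-2}g$. Indeed, both expressions are additive in $g$ modulo $2$. On a monomial $z^\alpha$ both give $\sum_i\alpha_iz^{2\alpha}/z_i$, because $Sq(z^\alpha)=z^\alpha\prod_i(1+z_i)^{\alpha_i}$.\done

\noindent\textbf{Proof of Theorem A.} By (\ref{sj}) and Lemma 4.2 there are $\kappa_j\in P$ with $s(\phi_j)=s_j+2\kappa_j$ in $H^*(G/T)$. For $j\le\ell$ we take $\kappa_j=\frac{\lambda-1}2x_j$, so that $\bar\kappa_j=0$. Write $\partial_j=\partial/\partial x_j$. By Lemma 3.3,
\[
\mathbf b(f_a,f_b)=\{f_a,f_b\}+2\sum_j\kappa_j\,\partial_jf_a\,\partial_jf_b .
\]
In particular $\{f_a,f_a\}$ is divisible by $2$. Since $H^*(G/T)$ is torsion free, in Lemma 4.1 we may take
\[
q'_{aa}=q_{aa}+\sum_{j>\ell}\bar\kappa_j(\partial_j\bar f_a)^2,\qquad
q'_{ab}=q_{ab}+2\sum_{j>\ell}\bar\kappa_j\,\partial_j\bar f_a\,\partial_j\bar f_b .
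\]
For $j>\ell$ the operator $\partial_j$ is a derivation of $\bar P\otimes\Bbbk$. Applying Lemma 2.1 ii) once for each such $j$ replaces $q'$ by $q$ without changing the cohomology algebra.\done

\noindent\textbf{Proof of Theorem B.} Let $K=\Cl(\bar P;\bar f,0)$ be the ordinary Koszul algebra. The Koszul algebra over $P$ of the sequence $f_1,\dots,f_N,x_1,\dots,x_\ell$ maps onto both $K$ and $E_2^{*,*}(G;\Z)$. Both maps are quasi-isomorphisms, because $x_1,\dots,x_\ell$ and $f_1,\dots,f_N$ are regular. All three complexes are free over $\Z$, so
\begin{equation}\label{E3}
E_3^{*,*}(G;\Bbbk)\cong H^*(K\otimes\Bbbk)\quad\text{as algebras.}
\end{equation}
As $K$ and $\mathcal C(G)$ are the same complex, ii) follows from Theorem A.

For iii), let $\sigma_j\in P$ represent $s(\phi_j)$, with $\sigma_j=\lambda x_j$ for $j\le\ell$. Apply Lemma 2.3 to $M[\frac12]$ over $P[\frac12]$, with the representatives
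\[
\tfrac12\sum_j\sigma_j(\partial_jf_a)^2\qquad\text{and}\qquad\sum_j\sigma_j\,\partial_jf_a\,\partial_jf_b .
\]
Over $B'=\bar P\otimes\Bbbk$ the terms with $j\le\ell$ vanish, and Lemma 2.1 ii) removes the others. Together with Lemma 4.1 and (\ref{E3}), this proves iii).

It remains to prove i). The spectral sequence is additive in the coefficient group and commutes with filtered colimits, so we may assume that $\Bbbk$ is $\Z$ or $\Z/m$. All pages are then finitely generated. By ii), $E_3$ and $E_\infty$ have the same rank, so $\im d_r$ is finite for $r\ge3$. Write $t(V)$ for the order of the torsion subgroup of $V$. Then $t(E_{r+1})\le t(E_r)/|\im d_r|$. Also $t(H^*(G;\Bbbk))\le t(E_\infty)$, as one sees by restricting the filtration to the torsion subgroup. Since $t(H^*(G;\Bbbk))=t(E_3)$ by ii), every $d_r$ with $r\ge3$ vanishes.\done

\noindent\textbf{Remark 4.3.} The proofs use only that $G\to G/T$ is a principal torus bundle. So Theorems A and B hold for the total space of any principal torus bundle over $G/T$, with $x_1,\dots,x_\ell$ its Chern classes. The isomorphisms depend on choices. We do not claim that they respect coproducts, or that $\mathcal C(G)$ and $C^*(G)$ are quasi-isomorphic as dg algebras.\done

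\noindent\textbf{Example 4.4.} For $G=G_2$ one has
\[
H^*(G/T)=\Z[x_1,x_2,y]/\langle x_1^2+x_1x_2+x_2^2,\ 2y-x_1^3,\ y^2\rangle .
\]
The first relation has $\bar f_1=0$ and
\[
\{f_1,f_1\}=x_1(2x_1+x_2)^2+x_2(x_1+2x_2)^2=3x_1^3=6y .
\]
So $\xi_1$ is a cocycle of degree $3$, and its square is the nonzero class $y$ of order $2$. This agrees with \cite{B1}. In $E_3^{*,*}$, by contrast, every element of odd degree has square zero.\done

\section{Proof of Theorem C}

Fix a prime $p$. For a finitely generated abelian group $V$ put
\[
V_k=V/(pV+\{v:p^{k-1}v=0\})\cong p^{k-1}V/p^kV .
\]
Then $A_k:=A(G)_k$ is a finite dimensional quotient of the polynomial algebra $Q=\bar P\otimes\F_p$, which has $N-\ell$ variables.

\stat{Lemma 5.1.} \textsl{Each $A_k$ is a complete intersection.}

\bigskip\noindent\textbf{Proof.} By its definition, $A(G\times G)=A(G)\otimes A(G)$. Since $A(G)$ is the Chow ring of an algebraic group, pullback along the group multiplication makes it a connected graded Hopf algebra over $\Z$. The natural map $V_k\otimes W_k\to(V\otimes W)_k$ is an isomorphism, as one checks on cyclic groups. So $A_k$ is a connected commutative Hopf algebra over $\F_p$. By Borel's structure theorem \cite{B}, it is a tensor product of truncated polynomial algebras on one generator.\done

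\noindent\textbf{Proof of Theorem C.} By Theorem A, $H^*(G)$ is additively the cohomology of the Koszul algebra $K=\Cl(\bar P;\bar f,0)$. Give $\xi_a$ exterior degree $1$ and internal degree $|f_a|$. The mod $p$ Bockstein spectral sequence $(\mathcal B_k,\beta_k)$ of $K$ (see \cite{Br}) consists of bigraded algebras. The antiderivation $\beta_k$ preserves the internal degree and lowers the exterior degree by one. The part of $\mathcal B_k$ of exterior degree zero is $A_k$. We claim that
\begin{equation}\label{Bk}
\mathcal B_k\cong A_k\otimes\Lambda(\theta_1,\dots,\theta_\ell),
\end{equation}
where each $\theta_i$ has exterior degree $1$ and positive internal degree.

Suppose that $\mathcal B_k$ is the cohomology of the Koszul algebra over $Q$ of $N$ elements of positive degree. This is so for $k=1$. The ideal they generate has quotient $A_k$, so by Lemma 5.1 some $N-\ell$ of them generate it and form a regular sequence. A change of exterior generators makes the other $\ell$ elements zero. This gives (\ref{Bk}).

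It follows that $(\mathcal B_k,\beta_k)$ is the Koszul algebra over $A_k$ of the elements $\beta_k\theta_i$. Lift these $\ell$ elements to $Q$, and adjoin the $N-\ell$ relations of $A_k$. The Koszul algebra over $Q$ of the resulting $N$ elements has cohomology $\mathcal B_{k+1}$. So (\ref{Bk}) holds for all $k$ by induction.

Let $2w_{k,i}$ be the internal degree of $\theta_i$. In each internal degree, $\mathcal B_k$ and $K$ have the same Euler characteristic. Hence
\[
\mathcal P_k(u)\prod_i(1-u^{2w_{k,i}})=\frac{\prod_a(1-u^{|f_a|})}{\prod_{j>\ell}(1-u^{|x_j|})}.
\]
By (\ref{pres}), the right side is $(1-u^2)^\ell$ times the Poincar\'e polynomial of $G/T$, and so equals $\prod_i(1-u^{2w_i})$. This is (\ref{degrees}), which determines the $w_{k,i}$ one by one in increasing order.

Thus $\Phi_k$ is the Poincar\'e polynomial of $\mathcal B_k$. A summand $\Z/p^k$ of $H^j(G)$ contributes $u^{j-1}+u^j$ to each of $\Phi_1,\dots,\Phi_k$ and nothing to the later ones. A free summand contributes equally to all of them. The theorem follows.\done

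\section{Quotients of the classical groups}

\subsection{The groups $SU(n)/\Z_m$}

Let $n\ge2$, and let $m$ divide $n$. Put $\epsilon=m/2$ if $m$ is even and $\epsilon=0$ if $m$ is odd. Put $a_1=m$, and $a_k=\binom nk$ for $2\le k\le n$. We write $e_k$ for the elementary symmetric polynomials in $t_1,\dots,t_n$.

\stat{Lemma 6.1.} \textsl{For $G=SU(n)/\Z_m$ one may take $\mathcal C(G)$ to be the $\Z[\omega]$-algebra, $\deg\omega=2$, on pairwise anticommuting generators $\xi_1,\dots,\xi_n$ with}
\[
d\xi_k=a_k\omega^k,\qquad\xi_1^2=\epsilon\omega,\qquad\xi_k^2=0\quad(k\ge2).
\]

\noindent\textbf{Proof.} We have $H^*(G/T)=\Z[t_1,\dots,t_n]/\langle e_1,\dots,e_n\rangle$. The group $\im\tau$ has the basis $c_1=mt_1$ and $c_i=t_i-t_1$, $1<i<n$. Take these classes and $\omega=t_1$ as generators, each with $s_j=x_j$. In $P$ put
\[
t_1=\omega,\qquad t_i=\omega+c_i\quad(1<i<n),\qquad t_n=\omega-\tfrac nmc_1-c_2-\dots-c_{n-1}.
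\]
The relations are $f_1=m\omega-c_1$ and $f_k=e_k$ for $k\ge2$, so $\bar f_k=a_k\omega^k$.

Let $k,l\ge2$. In $H^*(G/T)$ we have $\partial e_k/\partial t_i=(-t_i)^{k-1}=:u_i$ and $\partial e_l/\partial t_i=(-t_i)^{l-1}=:v_i$, and all power sums of positive degree vanish. Hence $\partial f_k/\partial\omega=0$ there, and
\begin{align*}
\{f_k,f_l\}&=\tfrac{n^2}{m^2}c_1u_nv_n+\sum_{i=1}^n(t_i-t_1)(u_i-u_n)(v_i-v_n)\\
&=\bigl(\tfrac{n^2}m-n\bigr)\omega u_nv_n=2\tbinom{n/m}2c_1u_nv_n .
\end{align*}
Also $\{f_1,f_k\}=\frac nmc_1u_n$ and $\{f_1,f_1\}=m(m+1)\omega$. As $c_1=m\omega$ vanishes in $A(G)$, we may take $q_{11}=\epsilon\omega$ and all other $q_{kl}$ zero.\done

Let $p$ be a prime dividing $m$, and let $p^r$ and $p^\nu$ be the exact powers of $p$ in $n$ and $m$. Put
\[
k_0=1,\qquad k_i=p^{r-\nu+i}\quad(1\le i\le\nu),\qquad Q_p=\{k_1,\dots,k_\nu\}.
\]
For a nonempty set $I=\{i_0<\dots<i_l\}\subseteq\{0,\dots,\nu\}$ define
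\begin{equation}\label{RI}
R_{p,I}=p^{\nu-i_l}\,\omega^{k_{i_0}}\prod_{s=1}^l\Bigl(\sum_{i_{s-1}<j\le i_s}p^{\,j-i_{s-1}-1}\,\omega^{k_{i_s}-k_j}\rho_{2k_j-1}\Bigr),
\end{equation}
with the factors in increasing order of $s$. Let $h$ be the largest power of $2$ dividing $n/m$.

\stat{Theorem D.} \textsl{The ring $H^*(SU(n)/\Z_m)$ is the graded commutative ring generated by $\omega$, of degree $2$, and $\rho_{2k-1}$, of degree $2k-1$ for $2\le k\le n$, subject only to the following relations:}
\begin{enumerate}
\item[i)] $m\omega=0$\textsl{;}
\item[ii)] \textsl{$\frac m{p^\nu}R_{p,I}=0$ for all primes $p\mid m$ and all nonempty $I\subseteq\{0,\dots,\nu\}$;}
\item[iii)] \textsl{$\rho_{2k-1}^2=0$, except that $\rho_{2h-1}^2=\frac m2\omega^{2h-1}$ when $m$ and $n/m$ are both even.}
\end{enumerate}

\noindent\textbf{Proof.} Let $\mathcal C$ be the algebra of Lemma 6.1, with ring of cocycles $\mathcal Z$. By Lemma 2.1 i), it is the complex $\Z[\omega]\otimes\Lambda(\xi_1,\dots,\xi_n)$ with the product
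\begin{equation}\label{wedge}
\alpha\beta=\alpha\wedge\beta-(-1)^{|\alpha|}\epsilon\omega\,\iota\alpha\wedge\iota\beta,\qquad\iota=\partial/\partial\xi_1 .
\end{equation}

\textsl{Step 1. The classes $\rho_{2k-1}$.} Let $p\mid m$. For $k\le p^r$ we have
\begin{equation}\label{binom}
\binom nk=\frac nk\binom{n-1}{k-1},\qquad\binom{n-1}{k-1}=\prod_{0<j<k}\Bigl(\frac nj-1\Bigr)\equiv(-1)^{k-1}\bmod p .
\end{equation}
So the $p$-adic valuation of $a_k$ is $r-v_p(k)$ for $2\le k\le p^r$. Consequently $v_p(\gcd(a_1,\dots,a_k))$ drops exactly at the $k\in Q_p$. If $k\ge2$ lies in no $Q_p$, then $a_k$ is an integral combination of $a_1,\dots,a_{k-1}$. In that case choose a cocycle
\[
\rho_{2k-1}=\xi_k+\sum_{j<k}\gamma_j\omega^{k-j}\xi_j,\qquad\gamma_j\in\Z .
\]
For the indices in $Q_p$ define
\[
\zeta_0=\frac{n/p^r}{m/p^\nu}\,\xi_1,\qquad
\zeta_i=\xi_{k_i}-\frac1p\Bigl(\binom{n-1}{k_i-1}-1\Bigr)\omega^{k_i-k_{i-1}}\zeta_{i-1}\quad(1\le i\le\nu).
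\]
By (\ref{binom}) the coefficients are integers, and by induction
\[
d\zeta_i=D_i:=(n/p^r)\,p^{\nu-i}\omega^{k_i}.
\]
We therefore obtain cocycles
\[
\rho_{2k_i-1}=p\,\zeta_i-\omega^{k_i-k_{i-1}}\zeta_{i-1}\qquad(1\le i\le\nu).
\]

\textsl{Step 2. The increasing products of the $\rho$'s form a $\Z[\omega]$-basis of $\mathcal Z$.} Over $\Z[1/m][\omega]$, the $\rho$'s and $\xi_1$ form a basis of the span of the $\xi_k$. Over $\Z_{(p)}[\omega]$, $p\mid m$, a basis is given by
\begin{equation}\label{basis}
\zeta_0,\dots,\zeta_\nu\quad\text{and}\quad\rho_{2k-1},\ k\notin Q_p .
\end{equation}
Hence the $\rho$'s and $\zeta_\nu$ form a basis over $\Z_{(p)}[\omega^{\pm1}]$. Since $d\xi_1\neq0$ and $d\zeta_\nu\ne0$, the products of the $\rho$'s are a basis of the cocycles over $\Z[1/m][\omega]$ and over each $\Z_{(p)}[\omega^{\pm1}]$. The intersection of these rings is $\Z[\omega]$, which proves the claim.

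\textsl{Step 3. The coboundaries.} We have $m\omega\mathcal Z\subseteq\im d\subseteq\omega\mathcal Z$. So $\im d/m\omega\mathcal Z$ is the sum of its $p$-primary parts, $p\mid m$, and we may compute these after localizing at $p$. By (\ref{basis}), the ideal $\im d$ of $\mathcal Z$ is then generated by the elements $d(\zeta_{i_0}\wedge\dots\wedge\zeta_{i_l})$.

Over $\mathbb Q[\omega^{\pm1}]$ put $\theta_i=\zeta_i/D_i$. Then $d\theta_i=1$ and $\theta_j-\theta_{j-1}=\rho_{2k_j-1}/(pD_j)$. Moreover
\[
d(\theta_{i_0}\wedge\dots\wedge\theta_{i_l})=(\theta_{i_1}-\theta_{i_0})\wedge\dots\wedge(\theta_{i_l}-\theta_{i_{l-1}}).
\]
Multiplying by $D_{i_0}\cdots D_{i_l}$ gives
\[
d(\zeta_{i_0}\wedge\dots\wedge\zeta_{i_l})=(n/p^r)\,R^\wedge_{p,I},
\]
where $R^\wedge_{p,I}$ is (\ref{RI}) formed with the exterior product. Since $\iota\rho_{2k_j-1}$ is a multiple of $\omega^{k_j-1}$, formula (\ref{wedge}) shows that $R_{p,I}-R^\wedge_{p,I}\in\epsilon\omega^{k_1}\mathcal Z$. But $\epsilon\omega^{k_1}$ is a multiple of $R_{p,\{1\}}=R^\wedge_{p,\{1\}}=p^{\nu-1}\omega^{k_1}$. So the $R_{p,I}$ generate $\im d$ locally at $p$. The elements $\frac m{p^\nu}R_{p,I}$ are $p$-primary modulo $m\omega\mathcal Z$. It follows that the elements in i) and ii) generate $\im d$.

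\textsl{Step 4. Products.} By Step 2, $\mathcal Z$ is the Clifford algebra over $\Z[\omega]$ on the $\rho$'s. Their anticommutators are multiples of $2\epsilon\omega$, so they vanish modulo i). Write $\rho_{2k-1}=\sum_{j\le k}\gamma_j\omega^{k-j}\xi_j$. Then
\[
\sum_j\gamma_ja_j=0,\qquad\rho_{2k-1}^2=\gamma_1^2\,\epsilon\,\omega^{2k-1}.
\]
This square is zero if $m$ is odd. Let $m$ be even and take $p=2$, so that $k_1=2h$. Relation ii) for $I=\{1\}$ reads $\epsilon\omega^{2h}=0$, so the square vanishes for $k>h$. Finally let $2\le k\le h$. By (\ref{binom}), $v_2(a_1)=v_2(a_h)=\nu$, while $v_2(a_j)>\nu$ for $1<j<h$. So $\gamma_1$ is even if $k<h$. If $k=h$, then $\gamma_h=1$ and $\gamma_1$ is odd. Modulo i) and ii), the Clifford relations are therefore graded commutativity and iii).\done

For $m=n$, Theorem D is the presentation of $H^*(PU(n))$ in \cite[Theorem C]{D1}, with the relations normalized as in the table of \cite[Example 6.7]{D1}. The nonzero square in iii) does not occur in that case.

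\stat{Example 6.2.} The ring $H^*(SU(8)/\Z_4)$ is generated by $\omega,\rho_3,\rho_5,\dots,\rho_{15}$. We have $\rho_3^2=2\omega^3\neq0$, and the other $\rho$'s have square zero. The remaining relations say that the following elements vanish:
\[
4\omega,\quad2\omega^4,\quad\omega^8,\quad2\omega\rho_7,\quad\omega^5\rho_7+2\omega\rho_{15},\quad\omega^4\rho_{15},\quad\omega\rho_7\rho_{15}.
\]
The class $\rho_3^2$ maps to zero in cohomology with coefficients in any field.\done

\subsection{The groups $PSO(2n)$ and the half-spin groups}

Let $n\ge3$. Take variables $y_1,\dots,y_{n-1}$ with $\deg y_i=2i$, set $y_i=0$ for $i\ge n$, and put
\[
g_k=y_{2k}+\sum_{i=1}^{2k-1}(-1)^iy_iy_{2k-i}\qquad(1\le k<n).
\]
By Toda and Watanabe \cite{TW}, the cohomology of the flag manifold of $SO(2n)$ is
\begin{equation}\label{TW}
\Z[t_1,\dots,t_n,y_1,\dots,y_{n-1}]\big/\langle e_i-2y_i\ (1\le i\le n),\ g_k\ (1\le k<n)\rangle .
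\end{equation}

\stat{Corollary 6.3.} \textsl{The ring $H^*(PSO(2n))$ is the cohomology of the algebra over $\Z[\omega,y_1,\dots,y_{n-1}]$ on pairwise anticommuting generators $\xi_0,\dots,\xi_n,\eta_1,\dots,\eta_{n-1}$ with}
\begin{gather*}
d\xi_0=2\omega,\qquad d\xi_i=\tbinom ni\omega^i-2y_i\quad(i\ge1),\qquad d\eta_k=g_k,\\
\xi_0^2=\omega,\qquad\xi_1^2=\tbinom n2\omega-y_1,\qquad\xi_i^2=y_{2i-1}\quad(i\ge2),\qquad\eta_k^2=0 .
\end{gather*}
\textsl{For even $n$, the cohomology ring of the half-spin group $Ss(2n)$ is obtained in the same way, after setting $y_1=0$ and omitting the generator $\xi_1$.}

\bigskip\noindent\textbf{Proof.} For $G=PSO(2n)$ the group $\im\tau$ is the root lattice, with basis $c_1=2t_1$ and $c_i=t_i-t_1$, $2\le i\le n$. Take the $c_i$, $\omega=t_1$ and the $y_i$ as generators. In $P$ put $t_1=\omega$ and $t_i=\omega+c_i$ for $i\ge2$. The relations are $f_0=2\omega-c_1$, $f_i=e_i-2y_i$ and the $g_k$. Take $s_j=x_j$ for the generators of degree $2$. For $y_{2k}$, which is a square modulo $2$, take $s_j=0$.

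We claim that $2$ annihilates $A(G)$ in degrees $>2$. This ring is generated by $\omega$ and the $y_i$ with $i$ odd, and $2\omega=0$, $2y_i=\binom ni\omega^i$. If $n$ is even, all these generators are annihilated by $2$. If $n$ is odd, then $\omega=2y_1$, so $\omega^2=0$, $2y_i=0$ for $i\ge2$, and $2y_1^2=2y_2=0$. This proves the claim. In both cases $4y_1=0$.

In degree $2$ we have
\[
\{f_0,f_0\}=6\omega,\qquad\{f_0,f_1\}=2n\omega,\qquad\{f_1,f_1\}=6y_1+n(n-1)\omega,
\]
which gives the stated values. In higher degrees, by the claim, it is enough to know $\{f,g\}$ modulo $2$ for distinct relations, and $\{f,f\}$ modulo $4$.

For odd $j$, the derivative of every relation with respect to $y_j$ is even. So the variables $y_j$ contribute only multiples of $4$, and all $q$'s involving a relation $g_k$ vanish. Also $\{f_0,f_i\}$ is even. For $i,j\ge1$ put $u_k=\partial e_i/\partial t_k$ and $v_k=\partial e_j/\partial t_k$. Then
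\[
\{f_i,f_j\}\equiv\sum_kt_ku_kv_k+\omega\sum_{k\ne l}u_kv_l\mod4 .
\]
Both sums are symmetric polynomials, of positive degree if $i+j>2$. By (\ref{TW}), such polynomials are divisible by $2$ in $H^*(G/T)$, and decomposable ones by $4$. This settles the case $i\ne j$.

Let $i=j\ge2$. The second sum is twice a symmetric polynomial, so it is divisible by $4$. Since $u_k=\sum_a(-t_k)^ae_{i-1-a}$, the first sum equals $\sum_kt_k^{2i-1}$ modulo decomposables, and hence $(2i-1)e_{2i-1}$ by Newton's formula. Thus $\{f_i,f_i\}\equiv2y_{2i-1}\bmod4$. Theorem A now gives the first statement.

For even $n$, the character lattice of $Ss(2n)$ is spanned by the roots and $y_1$. So the torus bundle with Chern classes $c_1,\dots,c_n,y_1$ has total space $Ss(2n)\times S^1$. By Remark 4.3, its algebra is the one above with $y_1=0$. Replace the relation $f_1$ by $f_1-\frac n2f_0$. The new generator $\xi_1'$ is a cocycle. In the Chow ring its square is $(\binom n2+\frac{n^2}4)\omega=0$, and its anticommutators with the other generators vanish. So we may take the algebra to be $\mathcal C'\otimes\Lambda(\xi_1')$, where $\mathcal C'$ is the algebra in the second statement. Since $H^1(Ss(2n)\times S^1)=\Z$, dividing both cohomology rings by the ideal generated by $H^1$ gives $H^*(Ss(2n))\cong H^*(\mathcal C')$.\done

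\end{document}
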